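\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tr}{\operatorname{tr}}

\title{High moments and extreme growth\\ for linear stochastic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
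We determine the growth, as $p\to\infty$, of the moment Lyapunov exponent $\Lambda(p)$ of an arbitrary linear stochastic differential equation with constant coefficients. Either $\Lambda(p)/p$ has a finite limit, or $\Lambda(p)\sim c\,p^{1+1/\alpha}$, where $c>0$ and $\alpha$ is a rational number given by traces of words in the coefficients. We list the values of $\alpha$ that occur in each dimension and obtain the exact logarithmic tail of the solution. No irreducibility or H\"ormander condition is assumed.
\end{abstract}

\section{Introduction}

Moment Lyapunov exponents measure the intermittency of a linear system driven by noise. Their theory goes back to Molchanov (\cite{Mol}), Arnold (\cite{Arn}), Arnold-Oeljeklaus-Pardoux (\cite{AOP}), Baxendale (\cite{Bax}) and Baxendale-Stroock (\cite{BS}); see also the book \cite{Kha}. This paper is about moments of high order, which are governed by the rare trajectories that grow much faster than the typical ones.

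Let $B_0,\dots,B_m$ be real $d\times d$ matrices and let $W^1,\dots,W^m$ be independent Brownian motions. We consider the Stratonovich equation
\begin{equation}\label{sde}
dX_t=B_0X_t\,dt+\sum_{i=1}^mB_iX_t\circ dW^i_t,\qquad X_0=I,
\end{equation}
and, for $p>0$, its moment Lyapunov exponent
\[
\Lambda(p)=\lim_{t\to\infty}\frac1t\log\E\|X_t\|^p .
\]
The limit exists by subadditivity. The ratio $\Lambda(p)/p$ is nondecreasing, and It\^o's formula gives $\Lambda(p)=O(p^2)$ as $p\to\infty$. In the other direction there is the following classical result.

\begin{theorem}[\cite{AOP}]\label{thm-AOP}
Assume that the vector fields induced by $B_0,\dots,B_m$ on the projective space satisfy H\"ormander's condition. Then $\Lambda(p)/p\to\infty$, unless $B_1,\dots,B_m$ are skew-symmetric for a common inner product.
\end{theorem}

Quadratic growth is the behavior of geometric Brownian motion, and it corresponds to log-normal tails. When the noise is degenerate the true order may lie strictly between $p$ and $p^2$, already in dimension two.

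\begin{example}\label{ex-osc}
Consider the oscillator with random frequency
\begin{equation}\label{osc}
\ddot y+a_1\dot y+a_0y=\sigma y\,\dot W,\qquad \sigma>0 .
\end{equation}
For $a_1=0$ this is also the Schr\"odinger equation with a white noise potential. In the physics literature, Zillmer-Pikovsky (\cite{ZP}) and Fyodorov-Le Doussal-Rosso-Texier (\cite{FLRT}) found growth of order $p^{4/3}$ by numerical and asymptotic arguments. We prove in Section \ref{sec-osc} that
\begin{equation}\label{osc-result}
\Lambda(p)\sim\frac34\Big(\frac{\sigma^2}2\Big)^{1/3}p^{4/3},
\qquad
\log\Pp(\|X_t\|>e^L)\sim-\frac{L^4}{2\sigma^2t^3},
\end{equation}
as $p\to\infty$ and as $L\to\infty$ respectively.
\end{example}

This raises three questions for the general equation \eqref{sde}. Does $\Lambda$ always grow like a power? Which powers are possible? How is the power read from the matrices? To our knowledge these questions have remained open, even under the hypothesis of Theorem \ref{thm-AOP}. We answer them with no assumption on the coefficients. Let
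\[
\mathbb A_d=\Big\{1+\frac{2q}n:\ n,q\in\mathbb Z,\ n\ge1,\ q\ge0,\ n+q\le d\Big\}.
\]

\begin{theorem}\label{thm-1}
For any $B_0,\dots,B_m$, exactly one of the following holds as $p\to\infty$.
\begin{itemize}
\item[(1)] $\Lambda(p)/p$ has a finite limit.
\item[(2)] There exist $\alpha\in\mathbb A_d$ and $c\in(0,\infty)$ such that $\Lambda(p)\sim c\,p^{1+1/\alpha}$.
\end{itemize}
Every $\alpha\in\mathbb A_d$ occurs in dimension $d$, already with $m=1$.
\end{theorem}

Thus the superlinear orders are exactly $p^{4/3}$ and $p^2$ in dimension two, and $p^{6/5}$, $p^{4/3}$, $p^{3/2}$ and $p^2$ in dimension three. The same numbers $\alpha$ and $c$ give the tail of the solution.

\begin{theorem}\label{thm-2}
Fix $t_0>0$. In case (2) of Theorem \ref{thm-1}, as $L/t\to\infty$, uniformly in $t\ge t_0$,
\begin{equation}\label{tail}
\log\Pp\big(\|X_t\|>e^L\big)\sim-\frac{\alpha^\alpha}{(\alpha+1)^{\alpha+1}c^\alpha}\,\frac{L^{\alpha+1}}{t^\alpha}.
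\end{equation}
In case (1), with $d\ge2$, the variable $\|X_t\|^{2/(d-1)}$ has a finite exponential moment for each $t$.
\end{theorem}

Since \eqref{tail} is uniform in $t$, it describes both the law of $X_t$ at a fixed time and the far tail of the large deviations of $t^{-1}\log\|X_t\|$ in long time. Both theorems follow from our main result, Theorem \ref{thm-main}, which gives an algebraic formula for $\alpha$ and a variational formula for $c$. Moments of negative order are not considered.

In Example \ref{ex-osc} one finds the right answer by replacing $\dot W$ by a large constant and computing an eigenvalue. This recipe fails in general.

\begin{example}\label{ex-nil}
Let $E_{ij}$ be the elementary $3\times3$ matrices, and take $m=1$, $B_0=E_{21}-E_{32}$ and $B_1=E_{12}+E_{23}$. The matrix $B_0+vB_1$ is nilpotent for every $v\in\R$, so no constant value of the noise produces exponential growth. Nevertheless $\Lambda(p)\sim c\,p^{4/3}$ with $c>0$ (see Section \ref{sec-three}).
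\end{example}

Our strategy is to conjugate \eqref{sde} by a dilation depending on $p$, so that the $p$-th moment becomes a Laplace integral for an equation with small noise. Diagonal rescalings of linear equations were used by Pinsky-Wihstutz (\cite{PW}) to study the almost sure exponent under weak noise. The ratio $1+2q/n$ is the $\alpha$-index that Ben Arous-Wang (\cite{BAW}) attach to a word with $n$ noise letters and $q$ drift letters. We also use their device, introduced for nilpotent diffusions in short time, of fitting the dilation to this index.

Here the Lie algebra is arbitrary, and the noise may contain rotations, which no dilation can shrink. In the rescaled control problem these rotations become infinitely fast. The resulting homogenization problem is of the kind studied in \cite{FS} and \cite{DS}, and as in \cite{DS} we use the variational formula of Bou\'e-Dupuis (\cite{BD}). We treat the rescaled equation in Section \ref{sec-model}. In Section \ref{sec-general} we construct the dilation and prove that the limiting constant is positive. Section \ref{sec-examples} contains the computations for the examples.

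\section{High moments for a model equation with fast rotations}\label{sec-model}

In this section $k_1,\dots,k_m$ are skew-symmetric matrices, and $A^p$, $N_i^p$ ($p\ge1$) are bounded families of matrices which converge to $\bar A$, $\bar N_i$ as $p\to\infty$. Let $1\le\omega=\omega(p)\le\sqrt p$. We study the equation
\begin{equation}\label{model}
dY_\tau=A^pY_\tau\,d\tau+\frac1{\sqrt p}\sum_{i=1}^mC_i^pY_\tau\circ dW^i_\tau,\qquad C_i^p=\omega k_i+N_i^p,\qquad Y_0=I .
\end{equation}
Its It\^o drift is $\tilde A^p=A^p+\frac1{2p}\sum_i(C_i^p)^2$. The letter $C$ without indices denotes constants independent of $p$, and $\rho(\cdot)$ is the spectral radius.

\begin{lemma}\label{lem-apriori}
For all $r\ge1$ and $\tau\ge0$ we have $(\E\|Y_\tau\|^r)^{1/r}\le d\,e^{C\tau(1+r/p)}$.
\end{lemma}

\begin{proof}
Let $y$ be a unit vector and $\theta=Y_\tau y/|Y_\tau y|$. The matrices $p^{-1/2}C_i^p$ are bounded, so $\log|Y_\tau y|$ has bounded drift. Since $k_i$ is skew-symmetric, its martingale part is $p^{-1/2}\sum_i\int\langle\theta,N_i^p\theta\rangle\,dW^i$, whose bracket is at most $C\tau/p$. Hence $\E|Y_\tau y|^r\le e^{C\tau(r+r^2/p)}$. We conclude by summing the $L^r$ norms over an orthonormal basis.
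\end{proof}

For the rest of the section we assume in addition that
\begin{equation}\label{hyp}
\omega/\sqrt p\to0,\qquad\text{and either }\omega\to\infty\text{ or }k_1=\dots=k_m=0 .
\end{equation}
In particular $p^{-1/2}C_i^p\to0$ and $\tilde A^p\to\bar A$.

For a control $v\in L^2([0,T],\R^m)$, let $\cE(v)=\frac12\int_0^T|v|^2$ be its energy, and let $\Phi^p_\tau(v)$ solve
\begin{equation}\label{control}
\dot\Phi=\Big(A^p+\sum_iv_iC_i^p\Big)\Phi,\qquad\Phi_0=I .
\end{equation}
We write $\tilde\Phi^p_\tau(v)$ when $A^p$ is replaced by $\tilde A^p$. We can factor $\Phi=UZ$, where $U_0=Z_0=I$ and
\begin{equation}\label{frame}
\dot U=\omega\sum_iv_ik_iU,\qquad \dot Z=GZ,\qquad G=U^{-1}\Big(A^p+\sum_iv_iN_i^p\Big)U .
\end{equation}
The matrix $U$ is orthogonal, so Gronwall's lemma gives
\begin{equation}\label{gronwall}
\|\Phi^p_\tau(v)^{\pm1}\|\le\exp\Big(C\tau+C\int_0^\tau|v|\Big),
\end{equation}
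and likewise for $\tilde\Phi^p$. It also gives the following stability property.
\begin{itemize}
\item[(S)] For fixed $T$, a change of size $o(1)$ in $A^p$ and $N_i^p$ changes $\Phi^p_T(v)$ by $o(1)$, uniformly over controls of bounded energy.
\end{itemize}

\begin{definition}
We denote by $\Sigma_p$ the closure of $\{e^{-\cE(v)}\Phi^p_1(v):v\in L^2([0,1],\R^m)\}$.
\end{definition}

By \eqref{gronwall}, the matrix $e^{-\cE(v)}\Phi^p_1(v)$ is bounded and tends to $0$ as $\cE(v)\to\infty$, uniformly in $p$. So the sets $\Sigma_p$ are compact, uniformly bounded, and contain $0$.

\begin{lemma}\label{lem-limit}
As $p\to\infty$, $\Sigma_p$ converges in the Hausdorff metric to a compact set $\Sigma$.
\end{lemma}

\begin{proof}
By (S) we may replace $A^p,N_i^p$ by $\bar A,\bar N_i$. If all $k_i$ vanish there is nothing left to prove. Otherwise $\omega\to\infty$, and we write $\Psi^\omega(v)$ for the solution of \eqref{control} at time $1$.

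We claim that for any $E,\kappa>0$ there is $\omega_0$ with the following property. If $\omega\ge\omega_0$ and $\cE(v)\le E$, then for all sufficiently large $\omega'$ there is a control $v'$ with
\[
\|\Psi^{\omega'}(v')-\Psi^\omega(v)\|+|\cE(v')-\cE(v)|\le\kappa .
\]
The claim shows that any limit of points of $\Sigma_p$ along a subsequence is at distance $o(1)$ from $\Sigma_p$ as $p\to\infty$, which proves the lemma.

In \eqref{frame}, $G$ stays in a ball of $L^2$ when the energy is bounded. By the Arzel\`a-Ascoli theorem, the map $G\mapsto Z_1$ is weakly continuous on this weakly compact ball, hence uniformly so. Cut $[0,1]$ into $l$ equal intervals, with $l$ large in terms of $E$ and $\kappa$. It is then enough to find $v'$ for which the energy, the final rotation $U'_1$ and the integrals of $G'$ over these intervals are close to those of $v$.

Let $K$ be the closure of the group generated by the $e^{sk_i}$, and let $\delta>0$. By compactness, $K$ has a finite $\delta$-net made of products $\prod_je^{s_jk_{i_j}}$, say with $\sum_j|s_j|\le R$. So at speed $\omega'$ we can steer $U'$ from any point of $K$ to within $\delta$ of any other, in time $R/\omega'$ and with $|v'|\le1$. We call this a correction.

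On each of the $l$ intervals $[a,a+1/l]$ we repeat the following cycle. First correct $U'$ towards $U_a$. Then apply the control $s\mapsto v(a+s\omega'/\omega)$ for $0\le s\le\omega/(l\omega')$. During this second phase $U'$ stays within $\delta$ of $U_{a+s\omega'/\omega}$, since both are multiplied on the left by the same orthogonal matrix. We perform as many cycles as possible while keeping time for a last correction towards $U_{a+1/l}$. In the remaining time, which tends to $0$ as $\omega'\to\infty$, we use the zero control.

The corrections occupy a fraction at most $lR/\omega$ of each cycle. Therefore all the quantities to be compared differ by at most $C_E(\delta+lR/\omega)+o(1)$ as $\omega'\to\infty$. Choosing $\delta$ small and then $\omega_0$ large proves the claim.
\end{proof}

We define $c$ to be the logarithm of the joint spectral radius of $\Sigma$:
\begin{equation}\label{def-c}
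c=\lim_{l\to\infty}\frac1l\log\max\big\{\|S_l\cdots S_1\|:S_1,\dots,S_l\in\Sigma\big\}.
\end{equation}
It is finite because $\Sigma$ is bounded and contains $e^{\bar A}$. We use two classical facts about bounded sets of matrices. By Rota-Strang (\cite{RS}), for each $\kappa>0$ there is an operator norm $\|\cdot\|_*$ with $\max_{S\in\Sigma}\|S\|_*\le e^{c+\kappa}$. By Berger-Wang (\cite{BW}), for each $\kappa>0$ there are $l\ge1$ and $S_1,\dots,S_l\in\Sigma$ with $\rho(S_l\cdots S_1)>e^{(c-\kappa)l}$.

\begin{theorem}\label{thm-model}
Let $\kappa>0$. There is $C_\kappa$ such that, for all large $p$ and all $T\ge0$,
\begin{equation}\label{model-upper}
\frac1p\log\E\|Y_T\|^p\le(c+2\kappa)T+C_\kappa .
\end{equation}
Moreover, for all large $p$ there is a complex linear form $\ell_p$ of norm one such that, for all $T\ge0$ and $y\in\R^d$,
\begin{equation}\label{model-lower}
\frac1p\log\E|Y_Ty|^p\ge(c-2\kappa)T-C_\kappa+\log|\ell_p(y)| .
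\end{equation}
\end{theorem}

The proof rests on two lemmas, one for each bound.

\begin{lemma}\label{lem-upper}
For any operator norm $\|\cdot\|_*$,
\[
\limsup_{p\to\infty}\frac1p\log\E\|Y_1\|_*^p\le\log\max_{S\in\Sigma}\|S\|_* .
\]
\end{lemma}

\begin{proof}
Let $f(Y)$ be $\log\|Y\|_*$ truncated to $[-R,R]$. This function is bounded and uniformly continuous. By Lemma \ref{lem-apriori} with $r=2p$,
\begin{equation}\label{trunc}
\E\|Y_1\|_*^p\le\E e^{pf(Y_1)}+e^{-Rp}\,\E\|Y_1\|_*^{2p}\le\E e^{pf(Y_1)}+e^{(C-R)p}.
\end{equation}
The formula of \cite{BD} states that $\log\E e^{F(W)}=\sup_u\E[F(W+\int_0^\cdot u)-\cE(u)]$ for bounded measurable $F$, where $u$ ranges over progressively measurable processes of finite mean energy. Thus
\[
\frac1p\log\E e^{pf(Y_1)}=\sup_v\E\big[f(Y_1^v)-\cE(v)\big],
\]
where $Y^v$ solves \eqref{model} driven by $W+\sqrt p\int_0^\cdot v$. Comparing with $v=0$, we may restrict the supremum to $\E\,\cE(v)\le2R$.

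Let $\Phi=\Phi^p(v)$, which is an adapted process of finite variation. Then $Q=\Phi^{-1}Y^v$ solves the It\^o equation
\[
dQ=\sum_iH_iQ\,dW^i+\frac12\sum_iH_i^2Q\,d\tau,\qquad H_i=p^{-1/2}\Phi^{-1}C_i^p\Phi,\qquad Q_0=I .
\]
Stop when the energy of $v$ reaches a level $E$. This happens before time $1$ with probability at most $2R/E$. Up to the stopping time, $\Phi^{\pm1}$ are bounded by \eqref{gronwall}, and so $H_i\to0$ uniformly by \eqref{hyp}. Since $E$ is arbitrary, $Y^v_1-\Phi^p_1(v)\to0$ in probability, uniformly in $v$. Finally, for every control,
\[
f(\Phi^p_1(v))-\cE(v)\le\max\Big(-R,\ \log\max_{S\in\Sigma_p}\|S\|_*\Big).
\]
We insert this in \eqref{trunc}, use Lemma \ref{lem-limit}, and let $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem-lower}
For any deterministic control $v$ on $[0,T]$, any $r>1$ and any $y\in\R^d$,
\[
\log\E|Y_Ty|^r\ge r\log|\tilde\Phi^p_T(v)y|-\frac r{r-1}\,p\,\cE(v).
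\]
\end{lemma}

\begin{proof}
Let $M=\exp(\sqrt p\int_0^Tv\cdot dW-p\,\cE(v))$. By the Cameron-Martin theorem and the linearity of \eqref{model}, $\E[MY_T]=\tilde\Phi^p_T(v)$. The norm of $M$ in $L^{r/(r-1)}$ is $\exp(p\,\cE(v)/(r-1))$. The result follows from H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-model}]
(1) Take the norm given by \cite{RS}. By Lemma \ref{lem-upper}, $\E\|Y_1\|_*^p\le e^{(c+2\kappa)p}$ for large $p$. Now $Y_T$ is a product of $\lfloor T\rfloor$ independent copies of $Y_1$ and one further independent factor, which is controlled by Lemma \ref{lem-apriori}. This gives \eqref{model-upper}.

(2) Take $S_1,\dots,S_l$ given by \cite{BW}. They are nonzero, so each is a limit of matrices $e^{-\cE(v)}\Phi_1^p(v)$ with controls of bounded energy. We concatenate these controls and use (S). For large $p$ we obtain a control $v_p$ on $[0,l]$, of bounded energy, such that $\Gamma_p=\tilde\Phi^p_l(v_p)$ satisfies
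\[
\log\rho(\Gamma_p)-\cE(v_p)\ge(c-\kappa)l .
\]
Let $\ell_p$ be a unit left eigenvector of $\Gamma_p$ for an eigenvalue of maximal modulus. Let $v$ consist of $j=\lfloor T/l\rfloor$ copies of $v_p$ followed by zero. By \eqref{gronwall},
\[
|\tilde\Phi^p_T(v)y|\ge e^{-Cl}\rho(\Gamma_p)^j|\ell_p(y)| .
\]
Lemma \ref{lem-lower} with $r=p$ now gives \eqref{model-lower}, because $\cE(v_p)/(p-1)\le\kappa l$ for large $p$.
\end{proof}

\begin{remark}
If all $k_i$ vanish, let $\bar\Phi$ solve \eqref{control} with coefficients $\bar A,\bar N_i$. Then \eqref{def-c} reads
\begin{equation}\label{c-control}
c=\lim_{T\to\infty}\frac1T\sup_v\big(\log\|\bar\Phi_T(v)\|-\cE(v)\big).
\end{equation}
\end{remark}

\section{General linear case}\label{sec-general}

We now bring \eqref{sde} to the form \eqref{model}. Let $\fh$ be the Lie algebra, and $\cB$ the unital associative algebra, generated by the noise matrices $B_1,\dots,B_m$. Let $\cJ$ be the radical of $\cB$, that is, its largest nilpotent ideal. We call the noise \emph{expanding} if some element of $\fh$ has an eigenvalue off the imaginary axis, and \emph{neutral} otherwise.

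\begin{definition}\label{def-index}
A \emph{word of type $(n,q)$} is a product, in any order, of $n$ factors taken in $\cJ$, of $q$ factors equal to $B_0$, and of any number of further factors taken in $\cB$. The \emph{index} of \eqref{sde} is $\alpha=1$ if the noise is expanding. If the noise is neutral, it is
\[
\alpha=\inf\Big\{1+\frac{2q}n:\ n\ge1\text{ and some word of type $(n,q)$ has nonzero trace}\Big\},
\]
with $\inf\emptyset=\infty$.
\end{definition}

\subsubsection*{Rotations and shears in a neutral noise}

By the Wedderburn-Malcev theorem, $\cB=\cS\oplus\cJ$ for a semisimple unital subalgebra $\cS$. The projection $\pi:\cB\to\cS$ is an algebra homomorphism, and we put $k_i=\pi(B_i)$. For $\xi\in\fh$ we write $\xi=\xi_S+\xi_N$ for the Jordan decomposition. Both parts are polynomials in $\xi$, so they belong to $\cB$.

\begin{lemma}\label{lem-neutral}
Assume that the noise is neutral.
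\begin{itemize}
\item[(1)] There is an inner product on $\R^d$ for which $k_1,\dots,k_m$ are skew-symmetric.
\item[(2)] The ideal of $\cB$ generated by $\{\xi_N:\xi\in\fh\}$ is $\cJ$.
\end{itemize}
\end{lemma}

\begin{proof}
We use two facts about a Lie algebra $\fg$ of real matrices (\cite{Jac}, Chapters II and III). First, $\fg$ acts completely reducibly if and only if it is the direct sum of a semisimple ideal and a center made of semisimple matrices. Second, if $\mathfrak r$ is the solvable radical of $\fg$, then $[\fg,\mathfrak r]$ consists of nilpotent matrices.

(1) The Lie algebra $\pi(\fh)$ generates $\cS$, so it acts completely reducibly. Its elements have imaginary spectrum, since $\pi(\xi)$ is annihilated by the minimal polynomial of $\xi$. Its semisimple part therefore contains no copy of $\mathfrak{sl}_2(\R)$, and is compact. Its center consists of semisimple matrices with imaginary spectrum. So $\pi(\fh)$ generates a relatively compact group, which preserves an inner product.

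(2) Let $\mathcal I$ be the ideal in question. The matrix $\pi(\xi_N)$ is the nilpotent part of the skew-symmetric matrix $\pi(\xi)$, so it vanishes. Hence $\mathcal I\subset\cJ$. Now let $\fh$ act on $\cB/\mathcal I$ by left multiplication. Each $\xi$ acts as $\xi_S$ does, hence semisimply. By the second fact, the image of $\fh$ has central radical. By the first, $\cB/\mathcal I$ is a completely reducible $\cB$-module. It is therefore annihilated by $\cJ$, which means that $\cJ\subset\mathcal I$.
\end{proof}

In the neutral case we use this inner product from now on. A change of norm affects $\log\E\|X_t\|^p$ only by $O(p)$, uniformly in $t$.

\subsubsection*{A flag adapted to the index}

Given a decomposition $\R^d=\bigoplus_wV_w$ indexed by finitely many real weights, a matrix is homogeneous of degree $j$ if it maps each $V_w$ into $V_{w+j}$. It has degree at most $j$ if it is a sum of homogeneous matrices of degrees at most $j$.

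\begin{proposition}\label{prop-flag}
Assume that the noise is neutral. Then $\alpha>1$. If $\alpha<\infty$, the infimum in Definition \ref{def-index} is attained and $\alpha\in\mathbb A_d$.

Put $b=2/(\alpha-1)$, with $b=0$ if $\alpha=\infty$. There is an orthogonal decomposition $\R^d=\bigoplus_wV_w$, with weights in $[-(d-1),0]$, in which $\cS$ is homogeneous of degree $0$, the elements of $\cJ$ have degree at most $-1$, and $B_0$ has degree at most $b$.
\end{proposition}

\begin{proof}
Consider a word of type $(n,q)$, $n\ge1$, with nonzero trace. This trace can be written $\tr(x_1\cdots x_{n+q})$, with $n$ factors in $\cJ$ and $q$ factors in $B_0\cB$. By Procesi's theorem (\cite{Pro}), the trace of a product of generic $d\times d$ matrices is a polynomial in the traces of products of at most $l_d$ of them, where $l_d$ depends only on $d$. Taking the multilinear part, we may assume that each $x_j$ occurs exactly once in each term. Some term is nonzero, and one of its factors is the trace of a word of type $(n',q')$ with $n'\ge1$, $q'/n'\le q/n$ and $n'+q'\le l_d$. So a finite infimum is attained. Words with $q=0$ and $n\ge1$ lie in $\cJ$ and have zero trace. Hence $\alpha>1$.

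Call $bq-n$ the height of a word of type $(n,q)$. Heights lie in a discrete subgroup of $\R$, since $b$ is rational. Let $F_w$ be the span of the ranges of all words of height at most $w$. Then $F_0=\R^d$ and
\begin{equation}\label{flag}
\cB F_w\subset F_w,\qquad\cJ F_w\subset F_{w-1},\qquad B_0F_w\subset F_{w+b}.
\end{equation}
By the definition of $b$, words of negative height have zero trace. Their span is closed under products, so it is an algebra of nilpotent matrices, and any product of $d$ of its elements vanishes.

Read a word from left to right, and cut it each time the height accumulated since the last cut becomes negative. Each completed piece has height in $[-1,0)$, and the remainder has nonnegative height. A word of height less than $-(d-1)$ thus has at least $d$ completed pieces, and vanishes. So $F_w=0$ for $w<-(d-1)$.

Let $V_w$ be the orthogonal complement in $F_w$ of the preceding space of the flag. The algebra $\cS$ is generated by the skew-symmetric matrices $k_i$, so it preserves each $V_w$. The bounds on the degrees follow from \eqref{flag}.

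Finally, let $\alpha<\infty$ and take a word attaining the infimum. It has height zero. Its trace is therefore unchanged if each factor is replaced by its component of degree $b$, $-1$ or $0$, according to its kind. This trace is nonzero, so there is a nontrivial closed walk on the set of weights with steps $b$ and $-1$. There are at most $d$ weights. A simple cycle extracted from this walk gives $b=n/q$ with $n,q\ge1$ and $n+q\le d$. Hence $\alpha\in\mathbb A_d$.
\end{proof}

\subsubsection*{Dilations and the main estimate}

Set $\omega=p^{(1-1/\alpha)/2}$. In the neutral case, take any decomposition as in Proposition \ref{prop-flag}, and let $D_p$ act on $V_w$ as multiplication by $\omega^w$. Conjugation by $D_p$ multiplies a homogeneous matrix of degree $j$ by $\omega^j$, and we have $\omega^b=p^{1/\alpha}$. In the expanding case $\omega=1$, and we take instead $D_p=I$ and $k_i=0$. In both cases we put
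\[
A^p=p^{-1/\alpha}D_pB_0D_p^{-1},\qquad N_i^p=\omega D_p(B_i-k_i)D_p^{-1},
\]
so that $C_i^p=\omega D_pB_iD_p^{-1}$.

The families $A^p$ and $N_i^p$ are bounded and convergent. In the neutral case, $\bar A$ is the component of degree $b$ of $B_0$, and $\bar N_i$ is the component of degree $-1$ of $B_i$. In the expanding case, $\bar A=0$ and $\bar N_i=B_i$. By Brownian scaling, the process
\begin{equation}\label{scaling}
Y_\tau=D_p\,X_{\tau p^{-1/\alpha}}\,D_p^{-1}
\end{equation}
solves \eqref{model} for a new Brownian motion. Condition \eqref{hyp} holds when $\alpha<\infty$. In all cases
\begin{equation}\label{cond}
\|D_p\|\le1,\qquad\|D_p^{-1}\|\le p^{(d-1)/2}.
\end{equation}

\begin{theorem}\label{thm-main}
Let $\alpha$ be the index of \eqref{sde}.
\begin{itemize}
\item[(1)] If $\alpha=\infty$, then $(\E\|X_t\|^p)^{1/p}\le Cp^{(d-1)/2}e^{Ct}$ for all $p\ge1$ and $t\ge0$.
\item[(2)] If $\alpha<\infty$, the constant $c$ defined by \eqref{def-c} is positive, and for each $t_0>0$,
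\begin{equation}\label{main}
\lim_{p\to\infty}\ \sup_{t\ge t_0}\Big|\frac{\log\E\|X_t\|^p}{t\,p^{1+1/\alpha}}-c\Big|=0 .
\end{equation}
The same holds with $|X_tx|$ in place of $\|X_t\|$, for any vector $x$ which lies in no proper subspace invariant under $B_0,\dots,B_m$.
\end{itemize}
\end{theorem}

An arbitrary initial vector $x\ne0$ is covered by restricting the equation to the smallest invariant subspace containing $x$. The positivity of $c$ comes from the next lemma, which turns a word of nonzero trace into an expanding control.

\begin{lemma}\label{lem-expand}
Let $\alpha<\infty$. There exist $T,E>0$ and $\varrho>1$ such that, for all large $p$, some control $v_p$ on $[0,T]$ satisfies $\cE(v_p)\le E$ and $\rho(\tilde\Phi_T^p(v_p))\ge\varrho$.
\end{lemma}

\begin{proof}
Let $\cG$ be the set of matrices $\Gamma$ with the following property: for each $\kappa>0$ there are $T>0$ and controls $v_p$ on $[0,T]$, of bounded energy, with $\limsup_p\|\Phi^p_T(v_p)-\Gamma\|\le\kappa$. Concatenation shows that $\cG$ is a semigroup. The zero control shows that $e^{s\bar A}\in\cG$ for $s>0$. By (S), it suffices to find $\Gamma\in\cG$ with $\rho(\Gamma)>1$.

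Let $H$ be the group generated by the $e^{sB_i}$, $1\le i\le m$. It is the connected Lie subgroup with Lie algebra $\fh$, and its linear span is $\cB$. We first observe that
\begin{equation}\label{reach}
h_p=\prod_je^{s_jB_{i_j}},\quad\sum_j|s_j|=O(\omega),\quad D_ph_pD_p^{-1}\to\Gamma
\qquad\Longrightarrow\qquad\Gamma\in\cG .
\end{equation}
Indeed, $D_pe^{sB_i}D_p^{-1}=e^{(s/\omega)C_i^p}$. So for any $T\le1$, the matrix $D_ph_pD_p^{-1}$ is the value at time $T$ of the solution of \eqref{control} without the drift $A^p$, for a control of size $O(1/T)$. This control has bounded energy for fixed $T$, and $\int|v|=O(1)$ uniformly in $T$. By \eqref{frame}, restoring the drift changes the solution by $O(T)$, uniformly in $p$. This proves \eqref{reach}.

If the noise is expanding, \eqref{reach} gives $H\subset\cG$. For a suitable $\xi\in\fh$ we have $\rho(e^\xi)>1$, and we are done.

Suppose that the noise is neutral. Taking $h_p$ constant in \eqref{reach} gives $\pi(H)\subset\cG$. Next let $\xi\in\fh$ and $s>0$. The powers of $e^{\xi_S}$ lie in a compact group, so they return to any neighborhood of $I$ with bounded gaps. Since $\omega\to\infty$, we can choose integers $j_p$ with $j_p/\omega\to s$ and $e^{j_p\xi_S}\to I$. Conjugation by $D_p$ is uniformly bounded on $\cB$. Hence
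\[
D_p(e^\xi)^{j_p}D_p^{-1}=\big(D_pe^{j_p\xi_S}D_p^{-1}\big)\exp\big(j_pD_p\xi_ND_p^{-1}\big)\longrightarrow e^{s\bar\xi},
\]
where $\bar\xi$ is the component of degree $-1$ of $\xi_N$. By \eqref{reach}, $e^{s\bar\xi}\in\cG$.

Take a word of nonzero trace which attains $\alpha$. By Lemma \ref{lem-neutral}(2) and multilinearity, we may assume that its $n$ factors in $\cJ$ have the form $\xi_N$, and that its further factors in $\cB$ belong to $H$. Passing to the components of top degree, as in the proof of Proposition \ref{prop-flag}, we get
\[
\tr(x_1g_1\cdots x_lg_l)\ne0,
\]
where $g_j\in\pi(H)$ and each $x_j$ is either $\bar A$ or some $\bar\xi$. The $x_j$ are homogeneous of nonzero degree, hence nilpotent. Therefore
\[
P(s_1,\dots,s_l)=\tr\big(e^{s_1x_1}g_1\cdots e^{s_lx_l}g_l\big)
\]
is a polynomial, in which the coefficient of $s_1\cdots s_l$ is nonzero. A nonconstant polynomial is unbounded on $(0,\infty)^l$. So some $\Gamma\in\cG$ has $|\tr\Gamma|>d$, and then $\rho(\Gamma)>1$.
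\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Part (1) follows from \eqref{scaling}, \eqref{cond} and Lemma \ref{lem-apriori} with $r=p$. Let now $\alpha<\infty$, $\gamma=1+1/\alpha$ and $\kappa>0$. The error terms below are uniform in $t$.

\emph{Upper bound.} We apply \eqref{model-upper} with $T=tp^{1/\alpha}$. By \eqref{scaling} and \eqref{cond}, for large $p$,
\begin{equation}\label{up}
\log\E\|X_t\|^p\le(c+2\kappa)\,t\,p^\gamma+O(p\log p).
\end{equation}
In particular $\limsup_p\Lambda(p)/p^\gamma\le c$.

\emph{Positivity.} We repeat the control of Lemma \ref{lem-expand} periodically and apply Lemma \ref{lem-lower} with $r=\lambda p$, $\lambda\ge2$. Letting the number of periods tend to infinity, we obtain
\[
\Lambda(\lambda p)\ge\frac{p^{\gamma}}T\big(\lambda\log\varrho-2E\big)
\]
for all large $p$. The bracket is positive when $\lambda$ is large. By the upper bound, $c>0$.

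\emph{Lower bound.} Assume $2\kappa<c$. Taking the supremum over unit vectors $y$ in \eqref{model-lower} gives
\[
\log\E\|X_t\|^p\ge(c-2\kappa)\,t\,p^\gamma-O(p\log p).
\]
Since $\gamma>1$, this and \eqref{up} prove \eqref{main}.

\emph{A fixed initial vector.} Let $x$ be as in the statement, $\kappa<1$ and $s_0=\kappa t_0$. Consider the complex linear forms $\ell$ such that $\ell(X_sx)=0$ almost surely for all $s\le s_0$. By uniqueness of the semimartingale decomposition, they form a space stable under $\ell\mapsto\ell B_i$, $0\le i\le m$. Their common kernel is an invariant subspace containing $x$, so this space of forms is zero. Hence there is $\delta>0$ such that, for all $\ell$,
\[
\max_{s\le s_0}\E|\ell(X_sx)|^2\ge\delta^2\|\ell\|^2 .
\]
We apply this to $\ell=\ell_pD_p$, whose norm is at least $p^{-(d-1)/2}$, and let $s$ be the maximizing time. We condition on the past at time $s$ and use \eqref{model-lower} with $y=D_pX_sx$. This gives
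\begin{align*}
\log\E|X_tx|^p&\ge(c-2\kappa)(t-s)p^\gamma+\log\E|\ell(X_sx)|^p-O(p)\\
&\ge(c-2\kappa)(1-\kappa)\,t\,p^\gamma-O(p\log p).
\end{align*}
The matching upper bound follows from \eqref{up}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-1} and \ref{thm-2}]
If $\alpha=\infty$, Theorem \ref{thm-main}(1) shows that the nondecreasing function $\Lambda(p)/p$ is bounded above. It also shows that the $L^r$ norm of $\|X_t\|^{2/(d-1)}$ is $O(r)$, which gives the exponential moment. If $\alpha<\infty$, then $\alpha\in\mathbb A_d$, and letting $t\to\infty$ in \eqref{main} gives $\Lambda(p)\sim cp^\gamma$.

The index $1$ is realized by $B_1=I$. Let $n,q\ge1$ with $n+q\le d$, and arrange the basis vectors $e_1,\dots,e_{n+q}$ in a cycle. Let $B_1$ send each of the first $n$ to its successor, and let $B_0$ send each of the last $q$ to its successor. Both matrices vanish on the other basis vectors. Then $B_1$ is nilpotent and $\cJ=B_1\cB$. A monomial in $B_0,B_1$ of positive length has nonzero trace only if it makes a whole number of turns around the cycle, and $\tr(B_0^qB_1^n)=1$. So the index is $1+2q/n$.

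It remains to prove \eqref{tail}. Consider any sequence $(t,L)$ with $t\ge t_0$ and $L/t\to\infty$. Put $a=L^{\alpha+1}/t^\alpha$, which tends to infinity, and $\zeta=L^{-1}\log\|X_t\|$. For $\lambda>0$, estimate \eqref{main} with $p=\lambda(L/t)^\alpha$ gives
\[
\frac1a\log\E e^{\lambda a\zeta}\longrightarrow c\lambda^\gamma .
\]
Chebyshev's inequality yields $\limsup a^{-1}\log\Pp(\zeta>1)\le-\sup_\lambda(\lambda-c\lambda^\gamma)$. It also shows that, under the law tilted by $e^{\lambda a\zeta}$, the variable $\zeta$ converges in probability to $z_\lambda=c\gamma\lambda^{\gamma-1}$. Hence, whenever $z_\lambda>1$,
\[
\liminf a^{-1}\log\Pp(\zeta>1)\ge c\lambda^\gamma-\lambda z_\lambda .
\]
As $z_\lambda$ decreases to $1$ the two bounds meet. Their common value is $-\alpha^\alpha(\alpha+1)^{-\alpha-1}c^{-\alpha}$.
\end{proof}

\section{Examples}\label{sec-examples}

\subsection{Theorem \ref{thm-main} at the indices $1$ and $\infty$}

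Suppose that $B_0,\dots,B_m$ have no common nontrivial invariant subspace, as is the case under the hypothesis of Theorem \ref{thm-AOP}. If $\alpha=\infty$, then $b=0$ and the flag \eqref{flag} is invariant, hence trivial. So $\cJ=0$ and the $B_i=k_i$ are skew-symmetric. This recovers Theorem \ref{thm-AOP}.

If the noise matrices alone act irreducibly, then $\cJ=0$, and the index is $1$ or $\infty$. Intermediate powers therefore require a reducible noise. When $\alpha=1$ we have $\bar A=0$, so $c$ does not depend on the drift. If moreover $m=1$, formula \eqref{c-control} gives $c=\frac12\max(\operatorname{Re}z)^2$, the maximum being over the eigenvalues $z$ of $B_1$.

\subsection{The oscillator with random frequency}\label{sec-osc}

\begin{proposition}
Equation \eqref{osc} has index $3$, and $c=\frac34(\sigma^2/2)^{1/3}$. Consequently \eqref{osc-result} holds.
\end{proposition}

\begin{proof}
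Here $B_0=E_{12}-a_0E_{21}-a_1E_{22}$, $B_1=\sigma E_{21}$ and $\cJ=\R E_{21}$. Since $\cJ^2=0$, a word of nonzero trace has $n\le q$. Since $\tr(B_0B_1)=\sigma$, we get $\alpha=3$. We take $V_0=\R e_1$ and $V_{-1}=\R e_2$. Then $\bar A=E_{12}$, $\bar N_1=\sigma E_{21}$ and $k_1=0$, so the limiting control system is $\ddot y=\sigma vy$.

Put $\mu=(\sigma^2/2)^{1/3}$, $s=\mu\tau$ and $\sigma v=\mu^2u$. The system becomes $y''=uy$, with energy $\frac14\int u^2ds$. The control $u\equiv1$ in \eqref{c-control} gives $c\ge\frac34\mu$.

For the converse, note that $z^4-4z+3=(z-1)^2(z^2+2z+3)\ge0$, and define
\[
\psi(z)=\tfrac12\Big(z^2-\sqrt{z^4-4z+3}\Big),\qquad\varphi(z)=\int_0^z\psi .
\]
Then $\psi^2-z^2\psi+z=\frac34$, and $\psi(z)=1/z+O(z^{-2})$ at infinity. So $\varphi(z)-\log|z|$ has finite limits $\varphi_\pm$ at $\pm\infty$. After squaring, the inequality $\psi(z)+\psi(-z)\le0$ is equivalent to
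\[
\sqrt{(z^4+3)^2-16z^2}\ge z^4-3 .
\]
This is clear if $z^4\le3$. If $z^4>3$ it reduces to $12z^4\ge16z^2$, which holds. Integrating, we find $\varphi_+\le\varphi_-$.

Let $y$ be a nonzero solution, $z=y'/y$, and $F=\log|y|+\varphi(z)$. The difference $F-\log|(y,y')|$ is bounded by an absolute constant. Between the zeros of $y$,
\[
F'=z+\psi(z)(u-z^2)\le z-z^2\psi+\psi^2+\tfrac14u^2=\tfrac34+\tfrac14u^2 .
\]
At a zero of $y$, the variable $z$ passes from $-\infty$ to $+\infty$, and $F$ jumps by $\varphi_+-\varphi_-\le0$. Thus the logarithmic growth over a time $s$, minus the energy, is at most $\frac34s+C$. Hence $c\le\frac34\mu$.
\end{proof}

\subsection{Two equations in dimension three}\label{sec-three}

In Example \ref{ex-nil}, $B_1$ is nilpotent and $\cJ=B_1\cB$. The matrix $B_1$ lowers the subscript of a basis vector by one, and $B_0$ raises it by one. So a word of nonzero trace has $n\le q$. Since $\tr(B_0^2B_1^2)=-1$, the index is $3$, as announced.

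The next equation shows the role of the uncounted factors in Definition \ref{def-index}. Take $B_0=E_{12}$ and $B_1=E_{31}$. They are strictly triangular in a common basis, so $\alpha=\infty$. Now add a second noise $B_2=E_{23}-E_{32}$, which is a pure rotation. The noise is still neutral, $\cJ$ is spanned by $E_{21}$ and $E_{31}$, and $\cJ^2=0$. The word $B_0B_2B_1$ has type $(1,1)$ and trace $1$, so $\alpha=3$. Thus the rotation raises the growth of $\Lambda$ from $O(p)$ to the order $p^{4/3}$. Counting $B_2$ in $n$ would have given the wrong order $p^{3/2}$.

\subsection{Diffusions on symmetric spaces}

Let $\sigma_1\ge\dots\ge\sigma_d$ be the singular values of $X_t$, and let $\mathsf d_t=(\sum_j\log^2\sigma_j)^{1/2}$. This is the Riemannian distance by which $X_t$ moves the base point of the symmetric space $GL_d(\R)/O(d)$. The following estimate takes the place of the Gaussian bound when the noise is degenerate.

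\begin{proposition}
If $\alpha<\infty$, there is $c'\in(0,\infty)$ such that, as $L/t\to\infty$ with $t\ge t_0$,
\[
\log\Pp(\mathsf d_t>L)\sim-c'\,\frac{L^{\alpha+1}}{t^\alpha}.
\]
\end{proposition}

\begin{proof}
Let $a=(a_1\ge\dots\ge a_d)$ be a nonzero integer vector, and put $\eta_a=|a|^{-1}\sum_ja_j\log\sigma_j$. Then $e^{|a|\eta_a}$ is the norm of $X_t$ in the representation
\[
{\det}^{a_d}\otimes\bigotimes_{j<d}\big(\textstyle\bigwedge^j\R^d\big)^{\otimes(a_j-a_{j+1})},
\]
in which it again solves an equation of the form \eqref{sde}. It follows that $t^\alpha L^{-\alpha-1}\log\Pp(\eta_a>L)$ has a limit in $[-\infty,0]$. If the index of the new equation is finite, this comes from \eqref{tail}. If it is infinite, the limit is $-\infty$, by Theorem \ref{thm-main}(1) and Chebyshev's inequality with $p=\lambda(L/t)^\alpha$ and $\lambda$ arbitrarily large.

For each $\kappa>0$ there is a finite set of vectors $a$ such that $(1-\kappa)\mathsf d_t\le\max_a\eta_a\le\mathsf d_t$. Hence $t^\alpha L^{-\alpha-1}\log\Pp(\mathsf d_t>L)$ also has a limit. Finally,
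\[
\log\|X_t\|\le\mathsf d_t\le\sqrt d\,\max\big(\log\|X_t\|,\log\|X_t^{-1}\|\big).
\]
The inverse transpose of $X_t$ solves \eqref{sde} with coefficients $-B_i^{\mathsf T}$, and this equation has the same index $\alpha$. By \eqref{tail}, the limit is finite and nonzero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arn} L. Arnold, A formula connecting sample and moment stability of linear stochastic systems, \emph{SIAM J. Appl. Math.} 44 (1984), 793--802.

\bibitem{AOP} L. Arnold, E. Oeljeklaus, E. Pardoux, Almost sure and moment stability for linear It\^o equations, in \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986, 129--159.

\bibitem{Bax} P. H. Baxendale, Moment stability and large deviations for linear stochastic differential equations, in \emph{Probabilistic Methods in Mathematical Physics (Katata/Kyoto, 1985)}, Academic Press, 1987, 31--54.

\bibitem{BS} P. H. Baxendale, D. W. Stroock, Large deviations and stochastic flows of diffeomorphisms, \emph{Probab. Theory Related Fields} 80 (1988), 169--215.

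\bibitem{BAW} G. Ben Arous, J. Wang, Very rare events for diffusion processes in short time, arXiv preprint, 2019.

\bibitem{BW} M. A. Berger, Y. Wang, Bounded semigroups of matrices, \emph{Linear Algebra Appl.} 166 (1992), 21--27.

\bibitem{BD} M. Bou\'e, P. Dupuis, A variational representation for certain functionals of Brownian motion, \emph{Ann. Probab.} 26 (1998), 1641--1659.

\bibitem{DS} P. Dupuis, K. Spiliopoulos, Large deviations for multiscale diffusion via weak convergence methods, \emph{Stochastic Process. Appl.} 122 (2012), 1947--1987.

\bibitem{FS} M. I. Freidlin, R. B. Sowers, A comparison of homogenization and large deviations, with applications to wavefront propagation, \emph{Stochastic Process. Appl.} 82 (1999), 23--52.

\bibitem{FLRT} Y. V. Fyodorov, P. Le Doussal, A. Rosso, C. Texier, Exponential number of equilibria and depinning threshold for a directed polymer in a random potential, \emph{Ann. Physics} 397 (2018), 1--64.

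\bibitem{Jac} N. Jacobson, \emph{Lie Algebras}, Interscience, 1962.

\bibitem{Kha} R. Khasminskii, \emph{Stochastic Stability of Differential Equations}, 2nd ed., Springer, 2012.

\bibitem{Mol} S. A. Molchanov, The structure of eigenfunctions of one-dimensional unordered structures, \emph{Math. USSR Izv.} 12 (1978), 69--101.

\bibitem{PW} M. A. Pinsky, V. Wihstutz, Lyapunov exponents of nilpotent It\^o systems, \emph{Stochastics} 25 (1988), 43--57.

\bibitem{Pro} C. Procesi, The invariant theory of $n\times n$ matrices, \emph{Adv. Math.} 19 (1976), 306--381.

\bibitem{RS} G.-C. Rota, G. Strang, A note on the joint spectral radius, \emph{Indag. Math.} 22 (1960), 379--381.

\bibitem{ZP} R. Zillmer, A. Pikovsky, Multiscaling of noise-induced parametric instability, \emph{Phys. Rev. E} 67 (2003), 061117.

\end{thebibliography}

\end{document}
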